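\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bD}{\mathbf D}
\newcommand{\CPb}{\overline{\CC P}{}^2}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\id}{id}

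\title[First obstruction to pseudoisotopy]{The first obstruction to pseudoisotopy is not always realized in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first obstruction of Hatcher and Wagoner assigns to a pseudoisotopy of $M$ an element of $Wh_2(\pi_1M)$, and in dimensions at least five every element occurs. We use instantons to show that this fails for smooth $4$-manifolds, for example for the product of a circle and the Poincar\'e sphere. As an application we obtain a homeomorphism of this manifold which is pseudoisotopic to the identity but is not isotopic to any diffeomorphism.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a compact smooth manifold and let $\cC(M)$ be its group of \emph{pseudoisotopies}, the diffeomorphisms of $M\times I$ which fix $M\times0\cup\partial M\times I$ pointwise. Iterating the suspension $\sigma:\cC(M)\to\cC(M\times I)$ produces the stable pseudoisotopy space $\cP(M)$. By Cerf \cite{Cerf} this is connected when $M$ is simply connected. In general its components were computed by Hatcher and Wagoner \cite{HW}, with a correction by Igusa \cite{I1}, by means of an exact sequence
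\begin{equation}\label{eq:HW}
K_3\ZZ[\pi_1M]\to Wh_1^+(\pi_1M;\ZZ_2\oplus\pi_2M)\to\pi_0\cP(M)\xrightarrow{\Sigma}Wh_2(\pi_1M)\to0.
\end{equation}
The map $\Sigma$ is the \emph{first obstruction}. As soon as $\dim M\ge5$, it takes $\pi_0\cC(M)$ onto $Wh_2(\pi_1M)$ \cite{HW}.

In \cite{I2} Igusa asks which elements of $\pi_0\cP(M)$ come from $\pi_0\cC(M)$ in low dimensions. The known results for $4$-manifolds are positive. Igusa lifted the image of $Wh_1^+(\pi_1M;\ZZ_2)$ when $M$ has a summand $\CC P^2$. Singh \cite{Singh} lifted the image of $Wh_1^+(\pi_1M;\pi_2M)$ for all $M$, and realized each element of $Wh_2(\pi_1M)$ after connected sum with enough copies of $S^2\times S^2$. Galvin and Nonino \cite{GN}, following Kwasik \cite{Kwasik}, realized both obstructions by topological pseudoisotopies of $M$ itself when $\pi_1M$ is good in the sense of Freedman.

In this paper we show that some elements cannot be realized smoothly. We write $k\CC P^2$ for the connected sum of $k$ copies of $\CC P^2$.

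\begin{customthm}{A}[Theorem \ref{thm:main}]\label{thm A}
Let $G\subset SU(2)$ be a finite group which contains a binary dihedral group of order $4p$, $p$ an odd prime, and let $Y=S^3/G$. Let
\[
M=(I\times Y)\#k\CC P^2\qquad\text{or}\qquad M=(S^1\times Y)\#k\CC P^2,\qquad k\ge0.
\]
There is a nonzero homomorphism $\omega:Wh_2(G)\to\ZZ_2$ such that no element $x$ of $Wh_2(G)\subset Wh_2(\pi_1M)$ with $\omega(x)\ne0$ is the first obstruction of a smooth pseudoisotopy of $M$. In particular, $\pi_0\cC(M)$ does not map onto $Wh_2(\pi_1M)$, onto $\pi_0\cP(M)$, or onto $\pi_0\cC(M\times I)$.
\end{customthm}

The hypothesis holds for the binary octahedral and icosahedral groups and for all binary dihedral groups which are not $2$-groups. The index of the image of $\Sigma$ can be arbitrarily large (Corollary \ref{cor:index}), although we do not determine the image exactly. The smallest example, of order $12$, has trivial Whitehead group \cite{Oliver}. So the phenomenon is separate from the problem of realizing Whitehead torsion by smooth $h$-cobordisms, which is discussed in \cite{KP}.

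Comparing Theorem \ref{thm A} with the topological realization theorem gives the following.

\begin{customthm}{B}[Theorem \ref{thm:homeo}]\label{thm B}
Let $P$ be the Poincar\'e homology sphere. There is a homeomorphism of $S^1\times P$ which is topologically pseudoisotopic to the identity but is not isotopic to any diffeomorphism.
\end{customthm}

Such a homeomorphism cannot be detected by its homotopy class or by the Casson--Sullivan invariant studied in \cite{Galvin}, since both are unchanged by pseudoisotopy.

The proof of Theorem \ref{thm A} uses a $\ZZ_2$-valued ``framing invariant'' $\nu(f)$ of a diffeomorphism $f$ (Definition \ref{def:nu}). It compares the linearized anti-self-duality operators on the mapping torus of $f$ at two flat connections: the trivial one, and the one with holonomy $G\subset SU(2)$. We compute it in two ways. If $f$ is the top of a pseudoisotopy $F$, then following the handle slides gives $\nu(f)=\omega(\Sigma F)$ (Theorem \ref{thm:formula}). On the other hand, the instantons of charge $1/|G|$ on the fibers of the mapping torus form an orientable surface with one end for each of the two flat connections. Modulo $2$, $\nu(f)$ is the Euler characteristic of this surface, so it vanishes (Theorem \ref{thm:vanish}).

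Several ingredients come from earlier work. For a single metric, counting the ends of this moduli space is an instance of a relation in Floer theory \cite{Froyshov,D2}; the use of instantons of small charge goes back to \cite{FS,Furuta}. Our treatment of index bundles extends Donaldson's treatment of orientations \cite{D1} from $w_1$ to $w_2$. Ruberman \cite{Ruberman} first applied one-parameter families of moduli spaces to diffeomorphisms, and spin structures on Seiberg--Witten moduli spaces are used in \cite{Sasahira}. Reading off a stabilization of $f$ from the middle level of a pseudoisotopy is an idea of Quinn \cite{Quinn}; see also Gabai \cite{Gabai}. Finally, $\omega$ is a $K_2$ analogue of the signs of determinants which Rothaus \cite{Rothaus} used to restrict the Whitehead torsion of relative $2$-complexes.

\section{Definition of the invariants}

We recall the first obstruction, define $\omega$, and then define the framing invariant. Throughout the paper $G\subset SU(2)$ is a finite nonabelian group and $\fg=\mathfrak{su}(2)\cong\RR^3$.

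\subsection{First obstruction}\label{ss:first}

For a group $\pi$, the Steinberg group $St(\ZZ\pi)$ has generators $x_{ij}(\lambda)$ which map to the elementary matrices $e_{ij}(\lambda)$. The kernel of this map is $K_2(\ZZ\pi)$. Let $W\subset St(\ZZ\pi)$ be generated by the elements $x_{ij}(g)x_{ji}(-g^{-1})x_{ij}(g)$ with $g\in\pm\pi$. Then
\[
Wh_2(\pi)=K_2(\ZZ\pi)/(K_2(\ZZ\pi)\cap W).
\]
A matrix is \emph{monomial} if each row and column has exactly one nonzero entry and these entries lie in $\pm\pi$.

Let $F$ be a pseudoisotopy of a connected $4$-manifold $M$ with fundamental group $\pi$. By \cite{HW} (see also \cite{Singh} and \cite[\S2.1]{GN}), the projection $h_0:M\times I\to I$ is joined to $h_1=h_0\circ F$ by functions $h_t$, with gradient-like vector fields, of the following kind. Before a time $t_0$, $n$ independent pairs of critical points of indices $2,3$ are born. After a time $t_1$ they die in independent pairs. For $t_0\le t\le t_1$ the function $h_t$ is Morse, the level $V_t=h_t^{-1}(\frac12)$ separates the two indices, and there are finitely many handle slides.

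The $\ZZ\pi$-intersection matrix of the belt spheres of the $2$-handles with the attaching spheres of the $3$-handles starts as the identity. A slide of $2$-handles multiplies it on the left, and a slide of $3$-handles on the right, by some $e_{ij}(\pm g)$. The corresponding product of the $x_{ij}(\pm g)$ is an element $y\in St(\ZZ\pi)$ whose image is a monomial matrix $m$. There is $y'\in W$ with image $m$, and
\[
\Sigma F=[y\,y'^{-1}]\in Wh_2(\pi).
\]
The homomorphism $\Sigma$ commutes with suspension. Both $\Sigma$ and the sequence \eqref{eq:HW} are natural for codimension zero inclusions.

\subsection{The homomorphism $\omega$}\label{ss:omega}

Let $\rho:G\to SO(\fg)$ be the adjoint representation. For each $g\in G$ choose a path in $SU(2)$ from $1$ to $g$, constant if $g=1$, and let $\rho_s(g)$, $s\in I$, be its image in $SO(3)$. Extend additively to $\rho_s:\ZZ G\to M_3(\RR)$. This is a ring homomorphism for $s=0,1$.

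Let $\Pi$ be the group of all paths in $GL(\RR)$, under pointwise multiplication, modulo homotopy fixing the endpoints. Using $3\times3$ blocks, put
\[
\Phi(x_{ij}(\lambda))=[e_{ij}(\rho_s\lambda)]\in\Pi,\qquad \Phi(m)=[\rho_s(m)]\in\Pi\quad\text{for $m$ monomial}.
\]
The first formula defines a homomorphism on $St(\ZZ G)$ because $M_3(\RR)$ is convex. The second defines a homomorphism on monomial matrices because $SU(2)$ is simply connected. Neither depends on the chosen paths. If $y'\in W$ has image $m$ then $\Phi(y')=\Phi(m)$, as one sees on generators by using inverse paths for $g$ and $g^{-1}$. So $\Phi$ sends $K_2(\ZZ G)$ to loops at the identity and kills $K_2(\ZZ G)\cap W$.

\begin{defn}
Let $\omega:Wh_2(G)\to\pi_1GL(\RR)=\ZZ_2$ be the homomorphism induced by $\Phi$. In the notation of \S\ref{ss:first},
\begin{equation}\label{eq:omega}
\omega(\Sigma F)=\Phi(y)\Phi(m)^{-1}.
\end{equation}
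\end{defn}

The standard involution of $Wh_2(G)$ transposes these loops and so preserves $\omega$. Thus $\omega(\Sigma F)$ does not depend on the conventions for sides and signs in the definition of $\Sigma$.

For any real representation $R$ of $G$, sending $x_{ij}(\lambda)$ to the path $e_{ij}(sR(\lambda))$ gives a homomorphism
\[
\varepsilon_R:K_2(\ZZ G)\to K_2(\RR)\to\pi_1GL(\RR)=\ZZ_2.
\]
The second map is nonzero on the symbol $\{-1,-1\}$ \cite[\S\S7, 10]{Milnor}. The homomorphism $\varepsilon_R$ is additive in $R$. It vanishes if $R$ has an invariant complex structure, since $SL(\CC)$ is simply connected. Deforming each path $\rho_s\lambda$ so that it passes through $0$ at $s=\frac12$ shows that
\begin{equation}\label{eq:symbols}
\omega=\varepsilon_{\rho\oplus\RR^3},
\end{equation}
where $\RR^3$ is the trivial representation.

\begin{lem}\label{lem:nonzero}
If $G$ contains a binary dihedral group of order $4p$, $p$ an odd prime, then $\omega\neq0$.
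\end{lem}

\begin{proof}
The map $\omega$ is compatible with inclusions of subgroups, so we may assume
\[
G=\langle a,b\mid a^p=b^4=1,\ bab^{-1}=a^{-1}\rangle.
\]
Then $\rho$ is the sum of a character which is trivial on $a$ and the real plane $R=\CC$, on which $a$ acts by a primitive $p$th root of unity $\zeta$ and $b$ acts by conjugation. By \eqref{eq:symbols} it suffices to find $x\in K_2(\ZZ G)$ with $\varepsilon_R(x)\ne0$ and with trivial image in $K_2(\ZZ[\ZZ_4])$, where $\ZZ_4=G/\langle a\rangle$.

Let $\Lambda=\ZZ G/(1+a+\dots+a^{p-1})$ and $\Lambda_\pm=\Lambda/(b^2\mp1)$. We write $\zeta$ for the image of $a$. We have fiber products of rings along surjections
\[
\ZZ G=\ZZ[\ZZ_4]\times_{\mathbb F_p[\ZZ_4]}\Lambda,\qquad \Lambda=\Lambda_+\times_{\Lambda_+/2}\Lambda_-.
\]
The ring $\mathbb F_p[\ZZ_4]$ is a product of finite fields. Since $2$ is unramified in $\ZZ[\zeta]$, the skew group ring $\Lambda_+/2$ is the ring of $2\times2$ matrices over $\ZZ[\zeta+\bar\zeta]/2$, which is also a product of finite fields. So both rings have trivial $K_2$. For a fiber product along two surjections, a pair of $K_2$ classes with the same image lifts to the fiber product \cite[Theorem 6.4]{Milnor}. Therefore every element of $K_2(\Lambda_+)$ lifts to an element of $K_2(\ZZ G)$ which is trivial in $K_2(\ZZ[\ZZ_4])$.

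Put $z=-(\zeta+\dots+\zeta^{(p-1)/2})$, so that $z+\bar z=1$. Then $\eta=z(1+b)$ is an idempotent in $\Lambda_+$ which has rank one on $R$. The unit $1-2\eta$ acts on $R$ with eigenvalues $-1,1$. So the symbol $\{-1,1-2\eta\}\in K_2(\Lambda_+)$ maps to $\{-1,-1\}\in K_2(\RR)$, and we take $x$ to be a lift of it as above.
\end{proof}

\subsection{The anti-self-duality operator}

Our references for gauge theory are \cite{DK,D2}. Give $Y=G\backslash S^3$ its round metric and let $r$ be the first coordinate on $\RR\times Y$. The form $q^{-1}dq$ on the unit quaternions descends to a flat connection on the trivial $SU(2)$-bundle over $Y$. We use its holonomy to identify $\pi_1Y$ with $G$. The standard instanton on $\HH-0=\RR\times S^3$ descends to
\[
J=\frac{e^{2r}}{1+e^{2r}}\,q^{-1}dq.
\]
We orient $\RR\times Y$ so that $J$ is anti-self-dual. An \emph{instanton} means an anti-self-dual connection of finite energy, and its \emph{charge} is its energy divided by $8\pi^2$. The charge of $J$ is $1/|G|$.

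Let $Z$ be a closed oriented simply connected $4$-manifold and let
\[
V=(\RR\times Y)\#Z,
\]
the sum being made inside a ball $B$. There are two flat connections on $V\times SU(2)$ which concern us. One is $\alpha_0=0$. The other, $\alpha_1$, is obtained from $q^{-1}dq$ by a gauge transformation supported near $B$ which makes it zero on $B$. For cohomology with coefficients in $\fg$ twisted by $\alpha_i$ we have
\[
H^0(Y;\alpha_1)=0,\qquad H^1(Y;\alpha_i)=H^1(V;\alpha_i)=0,\qquad H^2_c(V;\alpha_i)=H,
\]
where $H=H^2(Z;\fg)$. This carries a nondegenerate symmetric form.

All metrics on $V$ will be the product metric outside a compact set. Extend $r$ smoothly over $V$ and fix a small $\delta>0$. For a connection $A$ with flat limits, let
\[
D_A=(d_A^*,d_A^+)
\]
act on the $\fg$-valued $1$-forms $a$ with $e^{-\delta r}a\in L^2_3$, with values in $L^2_2$ with the same weight. This is a real Fredholm operator. On the cylinder it is invertible for $A=\alpha_0,\alpha_1$ \cite[Chapter 3]{D2}. The next lemma is well known; see \cite{Austin}.

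\begin{lem}\label{lem:cylinder}
Every instanton on $\RR\times Y$ has charge in $\frac1{|G|}\ZZ$. Up to gauge equivalence, those of charge $1/|G|$ with trivial limit at $-\infty$ are the translates of $J$. The operator $D_J$ is onto and its kernel is spanned by $\partial_rJ$.
\end{lem}

\begin{proof}
The lift to $\HH-0$ extends over $S^4$ by Uhlenbeck's theorem, so it has integer charge. An instanton of charge one is determined by its center and scale, and $G$-invariance forces the center to be $0$. The action of $G$ on the bundle is unique up to a character $G\to\{\pm1\}$, which is determined by the limit at $-\infty$. The kernel and cokernel of $D_J$ are the $G$-invariant parts of the deformation spaces $H^1=\HH\oplus\RR$ and $H^2=0$ of the instanton on $S^4$.
\end{proof}

\begin{lem}\label{lem:flat}
Let $A=\alpha_0$ or $\alpha_1$. Let $E\subset H$ be a maximal positive subspace and let $\iota$ be a linear map sending each $v\in E$ to a compactly supported $d_A$-closed $2$-form which represents $v$. Then, for every metric on $V$, the operator
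\[
D^\flat(a,v)=\big(d_A^*a,\ (d_Aa+\iota v)^+\big)
\]
is invertible.
\end{lem}

\begin{proof}
The sum with $Z$ lowers the index of $D_A$ by $3b^+(Z)=\dim E$, so $D^\flat$ has index zero. Suppose $D^\flat(a,v)=0$. By separation of variables, $a$ decays exponentially at $-\infty$, and at $+\infty$ it converges exponentially to $c\,dr$ with $c\in H^0(Y;A)$. If $A=\alpha_1$ then $c=0$. If $A=\alpha_0$ then integrating $d^*a=0$ gives $c=0$. The form $\varphi=d_Aa+\iota v$ is anti-self-dual, so Stokes' theorem gives
\begin{equation}\label{eq:stokes}
-\|\varphi\|^2=\int\langle\varphi\wedge\varphi\rangle=\int\langle\iota v\wedge\iota v\rangle.
\end{equation}
The right side is positive unless $v=0$. Hence $v=0$ and $d_Aa=0$. Then $a=d_A\psi$ with $\psi$ bounded, and $\|a\|^2=\langle d_A^*a,\psi\rangle=0$.
\end{proof}

We now put a copy of $J$ far out on one end. For large $L$, let $A_0^L$ be the translate of $J$ centered at $r=L$, cut off so that it equals $\alpha_0$ for $r\le L/2$ and $\alpha_1$ for $r\ge3L/2$. Let $A_1^L$ be the translate centered at $r=-L$, cut off so that it equals $\alpha_0$ for $r\le-3L/2$ and $\alpha_1$ for $r\ge-L/2$. The two connections agree near infinity, and on any given compact set $A_i^L=\alpha_i$ once $L$ is large.

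Let $\ell$ be the inner product with a compactly supported form on the cylinder which is not orthogonal to $\partial_rJ$. Then $(D_J,\ell)$ is invertible. Let $\ell_0,\ell_1$ be the translates of $\ell$ by $L,-L$, scaled to have norm one.

\begin{lem}\label{lem:splice}
Fix a metric and $(E,\iota)$ as in Lemma \ref{lem:flat} for $\alpha_i$. There is $\epsilon>0$ such that, for all large $L$ and all $A$ within $\epsilon$ of $A_i^L$ in $C^2$, the operator
\[
(a,v)\mapsto\big(d_A^*a,\ (d_Aa+\iota v)^+,\ \ell_i(a)\big)
\]
is invertible. This holds uniformly for compact families of such data.
\end{lem}

\begin{proof}
This is the usual linear gluing argument \cite[\S3.3]{D2}. Let $Q_1$ be the inverse of $D^\flat$ and $Q_2$ the inverse of the translate of $(D_J,\ell)$. Choose $\beta_1^2+\beta_2^2=1$, with $\beta_1=1$ on the compact part of $V$ and $\beta_2=1$ near the instanton, whose derivatives are $O(1/L)$ and supported in the neck $L/4\le|r|\le L/2$ between the two. Then $\beta_1Q_1\beta_1+\beta_2Q_2\beta_2$ is uniformly bounded and is a two-sided inverse up to an error $O(1/L)+O(\epsilon)$.
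\end{proof}

\subsection{The framing invariant}

\begin{defn}
A \emph{marked diffeomorphism} of $V$ is a compactly supported diffeomorphism $\phi$ together with:
\begin{enumerate}
\item A smooth path $u_s$, $s\in I$, of automorphisms of $V\times SU(2)$ covering $\phi$ and equal to the identity outside a compact set, such that $u_i$ preserves $\alpha_i$ for $i=0,1$.
\item A path $\gamma_s$ in the orthogonal group $O(H)$, such that $\gamma_i$ is the automorphism of $H^2_c(V;\alpha_i)=H$ induced by $u_i$ for $i=0,1$.
\end{enumerate}
\end{defn}

Marked diffeomorphisms form a group under composition. Since $V$ is connected, the endpoints $u_i$ and $\gamma_i$ are determined by $\phi$.

Let $T=S^1\times I$, with coordinates $(t,s)$. The mapping tori of $\phi$, $u_s$ and $\gamma_s$ give a bundle over $T$ with fiber $V$, an $SU(2)$-bundle on its total space, and a vector bundle over $T$ with fiber $H$. Choose a maximal positive subbundle $E$ of the latter. On the fibers choose metrics, connections $A$ equal to $\alpha_0$ near $-\infty$ and to $\alpha_1$ near $+\infty$, and linear maps $\iota$ from $E$ to compactly supported $2$-forms. Over $S^1\times i$ we require that $A=A_i^L$ with $L$ large, and that $\iota$ is as in Lemma \ref{lem:flat}. We obtain a family of Fredholm operators over $T$,
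\begin{equation}\label{eq:family}
\bD(a,v)=\big(d_A^*a,\ (d_Aa+\iota v)^+,\ \ell_s(a)\big),\qquad \ell_s=(1-s)\ell_0+s\ell_1.
\end{equation}
It is invertible over $\partial T$ by Lemma \ref{lem:splice}, so it has an index in $KO(T,\partial T)$.

\begin{defn}\label{def:nu}
The \emph{framing invariant} of the marked diffeomorphism is
\[
\nu(\phi,u,\gamma)=w_2(\ind\bD)[T,\partial T]\in\ZZ_2.
\]
\end{defn}

The maximal positive subspaces of $H$ form a contractible space, and the other choices form convex sets. So $\nu$ is independent of the choices and of large $L$, and it is unchanged by deformations of $(\phi,u,\gamma)$. It is also a homomorphism. Indeed, two marked diffeomorphisms give a family over $(S^1\vee S^1)\times I$, whose $w_2$ is an element of $H^1(S^1\vee S^1;\ZZ_2)$, and the value of this class on any loop is $\nu$ of the monodromy.

\subsection{Dependence on markings}

\begin{lem}\label{lem:closed}
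Suppose that $\phi$ acts trivially on $H^2(V;\RR)$. Pull back the mapping torus of $\phi$ along a map from a closed surface $Q$ to $S^1$. On the total space take an $SU(2)$-bundle trivialized outside a compact set, with fiberwise connections $A$ equal to $\alpha_0$ near $-\infty$ and to $\alpha_1$ near $+\infty$. Then $\ind D_A\in KO(Q)$ has $w_1=w_2=0$.
\end{lem}

\begin{proof}
Insert a fixed path from $\alpha_1$ to $\alpha_0$ far out on the positive end. By linear gluing this changes the index by a trivial virtual bundle. So we may assume that the connections are trivial on both ends. The index then depends only on the real coefficient bundle and its trivialization at infinity, and it is additive in this bundle.

Let $\mathbb E$ be the associated $\CC^2$-bundle. The total space has dimension $6$, so $\mathbb E$ is pulled back from $S^4\subset\HH P^\infty$ by a map which is constant near infinity. Over $S^4$ the real bundles $ad\,\mathbb E\oplus\RR^5$ and $\mathbb E\oplus\mathbb E$ are isomorphic, since both have rank $8$ and $p_1=-4c_2(\mathbb E)$. Thus
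\[
\ind D_A+5\ind D_\RR=2\ind D_{\mathbb E}.
\]
By the proof of Lemma \ref{lem:flat}, $-\ind D_\RR$ is the bundle with fiber $H^+(V;\RR)$, which is trivial by hypothesis. The class $\ind D_{\mathbb E}$ is complex, so twice this class has $w_1=w_2=0$.
\end{proof}

Choose an orthogonal splitting $H=H^+\oplus H^-$ into definite subspaces. For a loop $\gamma$ in $O(H)\simeq O(H^+)\times O(H^-)$, let $[\gamma]\in\pi_1O=\ZZ_2$ be the stable class of its first component.

\begin{lem}\label{lem:marking}
Suppose that $\phi$ has a marking $(u',1)$ whose second part is the constant path at the identity. Then, for any marking $(u,\gamma)$ of $\phi$, the path $\gamma$ is a loop at the identity and
\[
\nu(\phi,u,\gamma)=\nu(\phi,u',1)+[\gamma].
\]
\end{lem}

\begin{proof}
The two markings have the same endpoints, so the two families \eqref{eq:family} can be glued to give a family over a torus. The sum of the two framing invariants is $w_2$ of its index, which is $\ind D_A+E-\RR$. By Lemma \ref{lem:closed} this equals $w_2(E)=[\gamma]$.
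\end{proof}

If $f$ is homotopic to the identity by a compactly supported homotopy, then parallel transport for the connection $s\alpha_1$ along the tracks of the homotopy gives a marking $(u',1)$. We write $\nu(f)=\nu(f,u',1)$. The same parallel transport lifts any compactly supported isotopy of a marked diffeomorphism to a deformation of marked diffeomorphisms.

\section{Computing the framing invariant using handles}\label{sec:handles}

To compute $\nu$ we need to know that diffeomorphisms supported near a circle contribute nothing. Let $V'=(\RR\times Y)\#Z'$ and $V=V'\#Z''$, where the second sum is made inside a ball $B''\subset B\#Z'$. Thus $Z=Z'\#Z''$. We allow $Z'=S^4$ and $B''=B$. Let $N\subset V'$ be the union of $B''$ and a $1$-handle, so $N\cong S^1\times D^3$, and put
\[
S=N\#Z''\subset V.
\]
On $N$ we can join $\alpha_0$ to $\alpha_1$ by flat connections $\alpha_s$ which vanish on $B''$. These extend by zero over $S$.

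Let $\phi$ be a diffeomorphism supported in the interior of $S$. Since $\pi_1\partial S\to\pi_1S$ is an isomorphism, $\phi$ has a unique lift $u_s$ which preserves $\alpha_s$ on $S$ and is the identity elsewhere. Let $\gamma_s$ be the induced automorphism of $H^2(S,\partial S;\alpha_s)=H^2(Z'';\fg)$, extended by the identity on $H^2(Z';\fg)$. We call $(u,\gamma)$ the \emph{flat marking} of $\phi$. The module $H_2(S;\ZZ[\pi_1N])$ is free on a basis of $H_2(Z'')$, and $\gamma_s$ is obtained from the matrix of $\phi$ on this module by substituting the adjoint holonomy of $\alpha_s$ for the generator of $\pi_1N$.

\begin{lem}[Excision]\label{lem:excision}
Let $\boldsymbol\phi$ be such a diffeomorphism with its flat marking. Let $\mathbf f=(f,u',\gamma')$ be a marked diffeomorphism of $V'$ such that $f$ and $u'$ are the identity near $N$, and let $\mathbf f\#\id$ be its extension to $V$ by the identity. Then
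\[
\nu\big((\mathbf f\#\id)\circ\boldsymbol\phi\big)=\nu(\mathbf f).
\]
In particular $\nu(\boldsymbol\phi)=0$ and $\nu(\mathbf f\#\id)=\nu(\mathbf f)$.
\end{lem}

We prove this in Section \ref{sec:excision}. Now let
\[
X=(\RR\times Y)\#k\CPb,
\]
let $F$ be a compactly supported pseudoisotopy of $X$, and let $f$ be its restriction to $X\times1$. Choose $B$ so that its interior contains a ball $B_0$ away from the summands $\CPb$ and from the support of $F$. Take a family $h_t$ as in \S\ref{ss:first}. Independent births and deaths can be moved without creating slides. So we may assume that $h_{t_0}$ and $h_{t_1}$ are obtained from $h_0$ and $h_1$ by inserting the same standard model of $n$ cancelling pairs in $B_0\times I$. Then
\[
V:=V_{t_0}=(\RR\times Y)\#Z,\qquad Z=k\CPb\#n(S^2\times S^2).
\]
The manifold $V$ is obtained from $X\times0$ by surgery on a framed link $c^-\subset B_0$, the attaching link of the $2$-handles. It is also obtained from $X\times1$ by surgery on the framed link $c^+\subset B_0$ of belt circles of the $3$-handles.

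We call a diffeomorphism of $V$ \emph{local} if it is supported in $S=N\#Z$ for some union $N$ of $B$ and a $1$-handle. In the second homology of $S$ or $V$, with any of our coefficients, let $U^-$ be the span of the belt spheres of the $2$-handles and $U^+$ the span of the attaching spheres of the $3$-handles. These are isotropic, with dual bases. The orthogonal complement of $U^+\oplus U^-$ comes from $k\CPb$.

\begin{lem}\label{lem:factor}
The diffeomorphism $f\#\id$ of $V$ is isotopic to $(\psi^-)^{-1}\psi^+$, where $\psi^\pm$ is a product of local diffeomorphisms, each of which preserves $U^\pm\subset H_2(S;\ZZ[\pi_1N])$. The first factors of $\psi^+$ (resp.\ $\psi^-$) correspond in order to the slides of $3$-handles (resp.\ $2$-handles). Each of these acts on $U^+$ (resp.\ $U^-$) by an elementary matrix whose image over $\ZZ G$ is the change of basis made by the slide. The remaining factors act by monomial matrices.
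\end{lem}

\begin{proof}
At a time $t$ when no $2$-handle is sliding, $V_t$ is obtained from $X\times 0$ by surgery on a framed link $c^-_t$. A compactly supported isotopy of $X$ carrying $c^-$ to $c^-_t$, with any ordering and parametrization of the handles, induces a diffeomorphism $V\to V_t$. We call this a \emph{lower chart}. Upper charts are defined in the same way using $X\times1$. Trivialize the family $V_t$ over $[t_0,t_1]$, so that charts become diffeomorphisms of $V$. We discuss lower charts; upper charts are treated by turning $h_t$ upside down.

\emph{Following the slides.} Start with the identity chart at $t_0$. Between slides we follow the isotopy of $c_t^-$, and the isotopy class of the chart is constant. Just before a slide, use the chart to identify the link with $c^-$. The slide takes place in a small neighborhood of the union of $c^-$ and an arc joining two of its components. Homotopic arcs in a $4$-manifold are isotopic, so after an isotopy fixing $c^-$ this neighborhood lies in some $N$. The slide replaces one component by its band sum with a parallel copy of another. The parallel copy bounds a disk in $B_0$ which is disjoint from the link and compatible with the framing. Pushing across this disk returns the new framed link to $c^-$ inside $N$. This gives a chart after the slide, equal to the old chart composed on the right with a local diffeomorphism. By the handle addition formula, applied in $N$, it acts on $U^-$ by the elementary matrix of the slide.

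\emph{Comparing two charts.} We claim that two lower charts at the same time differ by a product of local diffeomorphisms which are monomial on $U^-$. They differ by the diffeomorphism induced by a loop of framed links based at $c^-$. A loop contained in some $N\#k\CPb$ induces a local diffeomorphism which permutes the belt spheres, and so is monomial. It suffices to show that such loops generate.

Changes of ordering and parametrization can be made in $B_0$, so consider a loop of parametrized links, and forget the framings for the moment. It gives an element of the fundamental group $(\pi_2X\rtimes G)^n$ of the space of null-homotopic maps of $n$ circles. This group is generated by loops of embeddings in $B\#k\CPb$ and by loops which drag one circle around a $1$-handle. So we may assume that our loop bounds a disk of maps. In a generic disk all the maps are embeddings, except for finitely many immersions with one double point. The loop is therefore a product of conjugates of small loops around these immersions. By isotopy extension, each conjugate is homotopic to a loop based at $c^-$ which takes place near the union of $c^-$ and one arc. As before, this can be moved into some $N$.

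Thus the unframed loop is a product of loops of the required kind. If some factor changes a framing then $X$ is not spin, so $k>0$, and every change of framings is achieved by a loop in $B\#k\CPb$. Inserting such loops and their inverses between the factors makes each factor preserve the framings. What remains is a loop of framings of $c^-$, which lies in $B_0$. This proves the claim.

\emph{The last time.} At $t_1$ the two links are again $c^-$ and $c^+$. Let $\psi^-,\psi^+$ be the charts given by the constant isotopies. By the two steps above they are products of the stated form. The map $(\psi^-)^{-1}\psi^+$ is the identity over $B_0$. Elsewhere it is given by flowing down the lines $F^{-1}(x\times I)$ from $X\times1$ to $X\times0$, which is $f$.
\end{proof}

\begin{thm}\label{thm:formula}
For every compactly supported pseudoisotopy $F$ of $X$, with top $f$, we have $\nu(f)=\omega(\Sigma F)$.
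\end{thm}

\begin{proof}
Give each local factor in Lemma \ref{lem:factor} its flat marking. This marks $\psi^\pm$, with paths $\gamma^\pm$ in $O(H)$, and $\nu(\psi^\pm)=0$ by Lemma \ref{lem:excision}. Following the isotopy, we get a marking $(u,\gamma)$ of $f\#\id$ with $\gamma=(\gamma^-)^{-1}\gamma^+$ and with framing invariant zero. By Lemma \ref{lem:marking}, and Lemma \ref{lem:excision} applied in a neighborhood of $B_0$, the path $\gamma$ is a loop at the identity and
\[
0=\nu(f\#\id)+[\gamma]=\nu(f)+[\gamma].
\]

It remains to compute $[\gamma]$. The path $\gamma^\pm$ lies in the stabilizer of $U^\pm\subset H$. Since $\gamma^+$ and $\gamma^-$ have the same endpoints, these lie in the intersection of the two stabilizers, which is $GL(U^+)\times O(3k)$. Each stabilizer deformation retracts to the intersection, by shrinking its unipotent radical, without changing the action on $U^\pm$. So $\gamma$ is homotopic to a loop in $GL(U^+)\times O(3k)$ whose first component is
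\[
\kappa_s=(\gamma_s^-|U^-)^{T}\,(\gamma_s^+|U^+)\in GL_{3n}(\RR).
\]
The diagonal of $U^+\oplus U^-$ is a maximal positive subspace of $H$. On it $O(3n)\subset GL(U^+)$ acts by the standard representation and $O(3k)$ acts trivially. Hence $[\gamma]$ is the class of $\kappa$ in $\pi_1GL(\RR)$.

The holonomy of $\alpha_s$ around a loop in $N$ is a path in $SU(2)$ from $1$ to the class of the loop in $G$. So each local factor contributes to $\gamma^\pm|U^\pm$ exactly the element of $\Pi$ which $\Phi$ assigns to its elementary or monomial matrix. Transposition puts the slides of $2$-handles on the left, as in the definition of $y$. Therefore
\[
\kappa=\Phi(m')\,\Phi(y)\,\Phi(m'')\in\Pi
\]
for monomial matrices $m',m''$. The same product over $\ZZ G$ is the matrix of $f\#\id$ on $U^+\subset H_2(V;\ZZ G)$, so $m'mm''=1$. Thus $\kappa$ is conjugate to $\Phi(y)\Phi(m)^{-1}$, which is $\omega(\Sigma F)$ by \eqref{eq:omega}.
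\end{proof}

\section{Vanishing of the framing invariant}

So far we have only used linear operators. We now use the nonlinear equation, by way of two standard theorems \cite[\S\S4.4, 5.1]{D2}. Both hold uniformly for a compact family of metrics which are fixed on the ends.

\emph{Compactness.} A sequence of instantons on $X$ with fixed limits and charge has a subsequence which converges, away from finitely many bubble points, to a chain. The chain consists of an instanton on $X$ and finitely many nonflat instantons on $\RR\times Y$ with matching limits. Each bubble has positive integer charge, and the total charge is preserved. If there are no bubbles and no cylinders, the subsequence converges in the moduli space.

\emph{Gluing.} If the members of a chain are regular (their linearized equations are surjective), then the instantons near the chain are regular. They are parametrized by the moduli of the members, the lengths of the necks, and the identifications of the bundles on the necks modulo automorphisms of the members. As the necks get longer, their distance from the connections obtained by cutting off and splicing tends to zero.

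\begin{thm}\label{thm:vanish}
Let $f$ be a compactly supported diffeomorphism of $X=(\RR\times Y)\#k\CPb$ which is homotopic to the identity with compact support. Then $\nu(f)=0$.
\end{thm}

\begin{proof}
Here $H$ is negative definite, so $E=0$ and $\bD=(D_A,\ell_s)$. Fix metrics on the fibers $X_t$ of the mapping torus of $f$. Let $\cB\to S^1$ be the bundle whose fiber is the space of gauge equivalence classes of connections on $X_t$ with limits $\alpha_0,\alpha_1$ and topological charge $1/|G|$. These connections are irreducible because $\alpha_1$ is, so $\cB$ is a Hilbert manifold. To define $\cB$ we use the usual norms with exponential decay on both ends. Since $\alpha_1$ has no cohomology on $Y$, this change of weight on the positive end does not affect the kernel or cokernel of $D_A$. The family in Definition \ref{def:nu} gives a map $T\to\cB$. Let $\cM\subset\cB$ be the set of instantons. By Lemma \ref{lem:splice}, $D_A$ has index one, so $\cM$ has expected dimension two.

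\emph{The ends of $\cM$.} No bubbles occur, since the charge is less than one. By Lemma \ref{lem:cylinder}, a nonflat instanton on the cylinder uses up all of the charge. So a divergent sequence in $\cM$ has a subsequence converging to a flat connection on some $X_t$ together with one instanton on one of the ends. The other end carries $\pi_1X$ and so determines the flat connection. By Lemma \ref{lem:cylinder} there are just two possibilities for each $t$: the connection $\alpha_0$ with $J$ on the positive end, and the connection $\alpha_1$ with $J$ on the negative end.

Both chains are regular and rigid, since $H^1(X;\alpha_i)=H^+(X;\alpha_i)=0$ and $D_J$ is onto with kernel given by translation. There is no choice of identification on the neck. For $\alpha_1$ this is because it is irreducible, and for $\alpha_0$ the choice is absorbed by the automorphisms of the trivial connection on $X_t$. Therefore, outside a compact set, $\cM$ consists of two cylinders $S^1\times[L_0,\infty)$ of regular points. The point $(t,L)$ of the $i$th cylinder is represented by a connection whose distance from $A_i^L$ tends to zero as $L\to\infty$. By elliptic regularity this holds in $C^2$.

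The set of nonregular points of $\cM$ is compact. Make the equation transverse by a small finite-dimensional perturbation, supported in a neighborhood of this set on which the equation is proper \cite[\S4.3]{DK}. Cutting off the cylinders at a large $L$ now leaves a compact surface $\cM_0$ with exactly two boundary circles. We join these circles to the two components of $\partial T$ by straight lines of connections. Along these lines $(D_A,\ell_i)$ is invertible by Lemma \ref{lem:splice}, so we may regard them as part of $T$. We obtain a closed surface
\[
Q=\cM_0\cup T\longrightarrow\cB.
\]

\emph{The index over $\cM_0$.} Extend $\ell_0,\ell_1$ to any family of functionals $\ell$ over $\cM_0$. Consider the operator which sends a variation $(a,\dot t)$ to $d_A^*a$, the linearization of the perturbed equation, $\ell(a)$, and $\dot t$. It is homotopic to $(D_A,\ell)\oplus\id_\RR$ through operators which are invertible over $\partial\cM_0$. Its first two components are surjective with kernel $T\cM_0$. So the index of $(D_A,\ell)$ in $KO(\cM_0,\partial\cM_0)$ is $T\cM_0-\RR^2$, trivialized on the boundary by $(\ell,dt)$. The vector field with $\ell=1$ and $dt=0$ is transverse to the boundary. Hence the relative $w_2$ of this index is the Euler characteristic $\chi(\cM_0)$ modulo $2$. Adding the contribution of $T$ gives
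\begin{equation}\label{eq:euler}
w_2(\ind D_A)[Q]=\chi(\cM_0)+\nu(f)\pmod 2.
\end{equation}

\emph{The index over $Q$.} If we divide only by the gauge transformations which tend to $1$ on both ends, we get a principal bundle over $\cB$ with group $(SU(2)\times\{\pm1\})/\pm1\cong SU(2)$. This has a section over $Q$. After smoothing and cutting off near infinity, the family over $Q$ is therefore of the kind considered in Lemma \ref{lem:closed}. So its index has $w_1=w_2=0$. The vanishing of $w_1$ shows that $\cM_0$ is orientable. As it has two boundary circles, $\chi(\cM_0)$ is even. The vanishing of $w_2$ and \eqref{eq:euler} now give $\nu(f)=0$.
\end{proof}

\begin{rem}
After connected sum with $S^2\times S^2$ we have $H^+(X;\alpha_i)\ne0$, and the two chains are no longer regular. This is why there is no conflict with the stable realization theorem of \cite{Singh}.
\end{rem}

\section{Obstructions which are not realized}

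The manifolds $I\times Y$ and $S^1\times Y$ have orientation reversing diffeomorphisms, so it makes no difference whether we add $k\CC P^2$ or $k\CPb$. Theorems \ref{thm:formula} and \ref{thm:vanish} give the following.

\begin{thm}\label{thm:interval}
For every finite nonabelian $G\subset SU(2)$, every $k\ge0$ and every smooth pseudoisotopy $F$ of $(I\times Y)\#k\CC P^2$, we have $\omega(\Sigma F)=0$.\qed
\end{thm}

We reduce the closed case to this one by unwrapping the circle. Note that $Wh_2(G)$ is a direct summand of $Wh_2(\ZZ\times G)$.

\begin{lem}\label{lem:unwrap}
If $x\in Wh_2(G)$ is the first obstruction of a pseudoisotopy $F$ of $M=(S^1\times Y)\#k\CC P^2$, then it is the first obstruction of a pseudoisotopy of $(I\times Y)\#k'\CC P^2$ for some $k'$.
\end{lem}

\begin{proof}
Let $Y_1\subset Y$ be a handlebody of a Heegaard splitting. Write $S^1=\RR/\ZZ$ and make the connected sum in a ball $B_1\subset(\frac12,1)\times Y_1$. Let $\lambda$ be a diffeomorphism of $\RR$ with $\lambda(r)=r$ for $r\le0$ and $\lambda(r)=r+1$ for $r\ge\frac12$. We let it act on $\RR\times Y$ and put $B'=\lambda^{-1}(B_1)\subset(0,\frac12)\times Y_1$. If $\widetilde M$ is the infinite cyclic cover of $M$, then $\lambda$ induces a diffeomorphism
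\[
\widetilde M-B'\longrightarrow\widetilde M-(B_1\#k\CC P^2).
\]
Let $M'=M-int\,B'$. After an isotopy we may assume that $F$ is supported in $M'\times I$. Indeed, the image under $F$ of a vertical framed arc can be straightened by an isotopy, since $\dim(M\times I)=5$ and the top end of the arc is free to move.

Let $F'$ be any pseudoisotopy of $M'\times I^d$. Lift it to a pseudoisotopy $\widetilde F'$ of $\widetilde M\times I^d$, and let $\lambda_*\widetilde F'$ be the conjugate of $\widetilde F'$ by $\lambda$, extended by the identity. Since $\widetilde F'$ commutes with translation and moves points a bounded distance,
\[
\Delta F'=\widetilde F'\circ(\lambda_*\widetilde F')^{-1}
\]
has compact support. The operation $\Delta$ respects isotopies. It commutes with suspension, because suspension is a homomorphism which is natural for coverings and codimension zero embeddings. The pseudoisotopy $\Delta F$ is supported in a submanifold $(I\times Y)\#k'\CC P^2$ of $\widetilde M$. We claim that $\Sigma\Delta F=x$.

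Take $d$ large. There is a pseudoisotopy $F_0$ of $(([\frac12,1]\times Y)\#k\CC P^2)\times I^d$ with $\Sigma F_0=x$. Then $\sigma^dF$ is isotopic to $F_0F_1$, where $F_1\in\cC(M'\times I^d)$ and $\Sigma F_1=0$. Let $M_1\subset M'$ be the part lying over $Y_1$, including the summands $\CC P^2$. The inclusion $M_1\to M'$ is onto on $\pi_1$ and $\pi_2$, and hence on $Wh_1^+$. By \eqref{eq:HW} we may take $F_1$ to be supported over $M_1$. Then $\Delta F_1$ is supported in the part of $\widetilde M\times I^d$ over $Y_1$. This has free fundamental group, and $Wh_2$ of a free group vanishes \cite{Waldhausen}. So $\Sigma\Delta F_1=0$.

The lift $\widetilde F_0$ is the product of all the translates of $F_0$, and $\lambda_*\widetilde F_0$ is the same product with one factor omitted. So $\Delta F_0=F_0$ and
\[
\Delta(F_0F_1)=\widetilde F_0\,(\Delta F_1)\,\widetilde F_0^{-1}\,F_0.
\]
Only finitely many translates of $F_0$ are involved in the conjugation, so it does not change $\Sigma$. Thus $\Sigma\Delta F=\Sigma F_0=x$.
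\end{proof}

\begin{thm}[Theorem \ref{thm A}]\label{thm:main}
Let $M$ be $(I\times Y)\#k\CC P^2$ or $(S^1\times Y)\#k\CC P^2$. If $x\in Wh_2(G)$ is the first obstruction of a smooth pseudoisotopy of $M$, then $\omega(x)=0$. If $G$ contains a binary dihedral group of order $4p$, $p$ an odd prime, then $\omega\ne0$, and $\pi_0\cC(M)$ does not map onto $Wh_2(\pi_1M)$, $\pi_0\cP(M)$ or $\pi_0\cC(M\times I)$.
\end{thm}

\begin{proof}
The first statement follows from Theorem \ref{thm:interval} and Lemma \ref{lem:unwrap}. The second follows from Lemma \ref{lem:nonzero}, since both $\pi_0\cP(M)$ and $\pi_0\cC(M\times I)$ map onto $Wh_2(\pi_1M)$.
\end{proof}

Finite covers give further restrictions.

\begin{cor}\label{cor:index}
Let $G$ be binary dihedral of order $4p_1\cdots p_d$, where the $p_i$ are distinct odd primes, and let $M$ be as in Theorem \ref{thm:main}. Then the image of $\pi_0\cC(M)$ in $Wh_2(\pi_1M)$ has index at least $2^d$.
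\end{cor}

\begin{proof}
Let $G_i\subset G$ be binary dihedral of order $4p_i$. Let $\omega_i$ be the transfer $Wh_2(G)\to Wh_2(G_i)$ followed by $\omega$. Lifting the family $h_t$ to a finite cover replaces its Steinberg word by the transfer of that word. So, by Theorem \ref{thm:interval} and Lemma \ref{lem:unwrap}, each $\omega_i$ vanishes on the elements of $Wh_2(G)$ which are realized on $M$. Choose $x_j\in Wh_2(G_j)$ with $\omega(x_j)=1$. It suffices to show that $\omega_i$ takes the value $\delta_{ij}$ on the image of $x_j$.

By \eqref{eq:symbols}, $\omega_i=\varepsilon_{R}$ where $R$ is induced from the representation $\rho\oplus\RR^3$ of $G_i$. By Mackey's formula, $R|G_j$ is a sum over the double cosets $G_jgG_i$ of representations induced from $\rho\oplus\RR^3$ on $G_j\cap gG_ig^{-1}$. Each $G_i$ is its own normalizer and its proper subgroups are cyclic. So these intersections are cyclic, except for the identity double coset when $i=j$, which contributes $\omega(x_j)=1$. On a cyclic group $\rho\oplus\RR^3$ has an invariant complex structure, so the other terms contribute zero.
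\end{proof}

\begin{thm}[Theorem \ref{thm B}]\label{thm:homeo}
There is a homeomorphism of $M=S^1\times P$ which is topologically pseudoisotopic to the identity but is not isotopic to any diffeomorphism.
\end{thm}

\begin{proof}
We use two results. First, $\Sigma$ extends to an isotopy invariant of topological pseudoisotopies of a compact $4$-manifold, and this extension is onto $Wh_2$ when the fundamental group is good \cite[Theorems 1.1, 1.2]{GN}. Second, a topological pseudoisotopy between diffeomorphisms of $M$ is isotopic rel boundary to a smooth one if and only if its Kirby--Siebenmann obstruction in $H_2(M;\ZZ_2)$ vanishes \cite[Theorem B]{OPR}.

Here $G$ is the binary icosahedral group, which contains the binary dihedral group of order $12$. The group $\ZZ\times G$ is elementary amenable, hence good. So there is a topological pseudoisotopy $F$ whose first obstruction is an element $x\in Wh_2(G)$ with $\omega(x)\ne0$. Let $f$ be its restriction to $M\times1$. If $f$ were isotopic to a diffeomorphism, we could isotope $F$ so that its top is a diffeomorphism. Since $H_2(M;\ZZ_2)=0$, we could then isotope $F$ to a smooth pseudoisotopy. This contradicts Theorem \ref{thm:main}.
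\end{proof}

\section{Proof of the excision lemma}\label{sec:excision}

We prove Lemma \ref{lem:excision} by the usual method for excision, which is to rotate two sheets into each other. The additional point is that the operators over $\partial T$ stay invertible during the rotation, because \eqref{eq:stokes} continues to hold.

Let $K\subset N$ be a collar of $\partial N$ on which $\phi$ is the identity, and let $DN=S^1\times S^3$ be the double of $N$. Put $C=(V'-N)\cup K$ and $C'=(DN-N)\cup K$. Gluing along $K$ gives
\[
C\cup S=V,\qquad C'\cup N=DN,\qquad C\cup N=V',\qquad C'\cup S=DN\#Z''.
\]
We make each of the four pieces into a family over $T$. For $C$ we use the mapping torus of $\mathbf f$, for $S$ that of $\boldsymbol\phi$, and for $C'$ and $N$ the product. Choose metrics which agree on $K$. Extend the flat connections $\alpha_s$ over $DN$. Over $(t,s)$ we put the connection $A=\alpha_s$ on $S$, $N$ and $C'$. On $C$ we take connections as in \eqref{eq:family} which agree with $\alpha_s$ on $K$.

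Take $E=E'\oplus E''$, according to the splitting $H=H^2(Z';\fg)\oplus H^2(Z'';\fg)$. Choose $\iota E'$ to be supported in $C-K$ and $\iota E''$ in $S-K$. By the definition of the flat marking we can arrange, for $v\in E''$ and for \emph{every} $s$, that $\iota v$ is $d_{\alpha_s}$-closed and represents $v$.

The closed manifolds have cohomology in degrees $0$ and $1$, which we remove by a correction on $C'\cong S^1\times D^3$. Choose a small ball in $C'-K$, trivialize the bundle there by parallel sections, and let $\beta$ be a bump function on the ball with integral one. For $x$ in the ball, choose a loop at $x$ in $C'-K$ which generates $\pi_1C'$ and depends smoothly on $x$. Let $\oint_xa\in\fg$ be the integral of $a$ over this loop, using parallel transport back to its initial point. Put
\[
\per(a)=\int\beta(x)\Big(\oint_xa\Big)dx.
\]
This is bounded on $L^2_3\subset C^0$ and has the following property.
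\begin{equation}\label{eq:period}
\text{If $d_Aa=0$ on $C'$ and $\per(a)=0$, then $a=d_A\psi$ on $C'$ with $\textstyle\int\beta\psi=0$.}
\end{equation}
To see this, trivialize the bundle on the universal cover by parallel sections and let $\psi$ be the primitive of $a$ with $\int\beta\psi=0$ on one lift of the ball. If $\tau$ is the deck transformation, then $\psi\circ\tau=g\psi+c$, where $g\in SO(\fg)$ is given by the holonomy and $c\in\fg$. We have $\per(a)=\int\beta(\psi\circ\tau-\psi)=c$. So $\psi$ descends to $C'$ when $\per(a)=0$.

\begin{proof}[Proof of Lemma \ref{lem:excision}]
For $0\le\vartheta\le\pi/2$, a \emph{$\vartheta$-twisted form} is a collection of forms on the four pieces which satisfy
\[
a_S=\cos\vartheta\,a_C-\sin\vartheta\,a_{C'},\qquad a_N=\sin\vartheta\,a_C+\cos\vartheta\,a_{C'}\qquad\text{on }K.
\]
The operators $d_A$ and $*$ preserve this condition. Since the rotation is orthogonal, inner products and integrals of wedge products are defined (counting the overlap once), and Stokes' theorem holds. For a twisted $1$-form $a$, $v\in E$ and $\xi\in\fg$ put
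\[
\bD_\vartheta(a,v,\xi)=\big(d_A^*a+\beta\xi,\ (d_Aa+\iota v)^+,\ \per(a),\ \ell_s(a)\big).
\]
Multiplication by a rotation whose angle runs from $0$ to $\vartheta$ across $K$ identifies the spaces for different $\vartheta$ and changes the operator by a term of order zero. So $\bD_\vartheta$ is a homotopy of Fredholm families over $T$. At $\vartheta=0$ it is the sum of the family \eqref{eq:family} for $(\mathbf f\#\id)\circ\boldsymbol\phi$ and a family on $DN$. At $\vartheta=\pi/2$ it is the sum of the family \eqref{eq:family} for $\mathbf f$ and a family on $DN\#Z''$. All of these operators have numerical index zero.

We show that $\bD_\vartheta$ is invertible over $S^1\times i$ for large $L$. By the proof of Lemma \ref{lem:splice}, it suffices to treat the operator in which $A=\alpha_i$ on all four pieces and the last component is omitted. This also has index zero. Let $(a,v,\xi)$ be in its kernel. As in Lemma \ref{lem:flat}, $a$ converges exponentially to $0$ at $-\infty$ and to $c\,dr$ at $+\infty$, with $c=0$ if $i=1$. If $i=0$, the section equal to $c$ on $C$ and to $0$ on $C'$ extends to a parallel twisted section. Pairing it with $d_A^*a+\beta\xi=0$ gives $c=0$. Now \eqref{eq:stokes} shows that $v=0$ and $d_Aa=0$.

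The form $a$ has a bounded primitive $\psi$ on $C$, because $\pi_1C=G$ is finite. By \eqref{eq:period} it has a primitive on $C'$ with $\int\beta\psi=0$. Rotating these gives primitives of $a_S$ and $a_N$ on $K$. They extend over $S$ and $N$, since $K$ is connected and carries the fundamental group of both. Thus $a=d_A\psi$ for a twisted section $\psi$, and
\[
0=\langle d_A^*a+\beta\xi,\psi\rangle=\|a\|^2.
\]
So $a=0$, and then $\xi=0$. This proves invertibility over $\partial T$. Hence $\bD_0$ and $\bD_{\pi/2}$ have the same index in $KO(T,\partial T)$.

Finally, on $DN$ and $DN\#Z''$ the connection is flat and the forms $\iota v$ are closed at every point of $T$. The argument just given, with $C$ omitted, shows that the families on these two manifolds are invertible over all of $T$. So they contribute nothing to the index, and the two framing invariants are equal.
\end{proof}

\end{document}
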